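\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{CorollaryX}[TheoremX]{Corollary}
\newtheorem*{Conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\CA}{\mathcal A}\newcommand{\CS}{\mathcal S}
\newcommand{\SH}{\operatorname{SH}}\newcommand{\CH}{\operatorname{CH}}
\newcommand{\hmu}{\hat\mu}\newcommand{\eps}{\epsilon}
\newcommand{\bb}{\mathbf b}

\begin{document}

\title[The Hofer--Zehnder conjecture for families of orbits]{On the Hofer--Zehnder conjecture for Reeb flows with families of closed orbits}
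\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Morse--Bott form of the Hofer--Zehnder conjecture for dynamically convex Reeb flows on $S^{2n-1}$, in all dimensions and with no symmetry assumption. If the prime closed orbits of such a flow have bounded periods, then they fill disjoint integral homology spheres of dimensions $2n_i-1$ with $\sum n_i=n$, as they do on an ellipsoid. We also show that a non-degenerate dynamically convex flow has either exactly $n$ prime closed orbits or infinitely many non-elliptic ones, and in the second case the reciprocals of their periods have infinite sum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
The subject of this paper is the set of closed orbits of the Reeb flow on the boundary $M$ of a smooth star-shaped domain $W\subset\R^{2n}$, $n\geq2$. The model case is the ellipsoid $E(a_1,\dots,a_n)$. Its closed orbits fill a disjoint union of spheres: a commensurability class made of $n_i$ of the numbers $a_1,\dots,a_n$ contributes $S^{2n_i-1}$. We show that, up to homology, the same holds for every dynamically convex Morse--Bott flow with bounded prime periods.

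When all the spheres are circles, this is an instance of the following conjecture, whose history is described in \cite{CGG1}.

\begin{Conjecture}[$n$ or $\infty$]
The Reeb flow on $M$ has either exactly $n$ or infinitely many prime closed orbits.
\end{Conjecture}

The upper bound is the contact Hofer--Zehnder (HZ) conjecture. Its Hamiltonian prototype for $\mathbb{CP}^n$ was proved, under a weak non-degeneracy assumption, by Shelukhin \cite{Sh}. The closest predecessors of the present work are due to \c Cineli, Ginzburg and G\"urel, and concern non-degenerate dynamically convex flows with finitely many prime closed orbits. In \cite{CGG1} they proved that exactly $n$ of these orbits are non-alternating, and that there are no others if $M$ is centrally symmetric. In \cite[Thm.\ A]{CGG3} they bounded the number of alternating orbits by $\max\{0,n-3\}$ without symmetry, which settles the case $n=3$. They also showed that the index constraints they use cannot exclude alternating orbits when $n\geq4$. For related results see \cite{CGG2}, and for lower bounds see \cite{LZ,CGG1,FZ}.

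At the opposite extreme are Besse flows, all of whose orbits are closed. Mazzucchelli and Radeschi \cite{MR} proved that on a convex Besse sphere the fixed point sets of the flow are integral homology spheres. In the Hamiltonian setting, pseudo-rotations with non-isolated fixed points were studied by Atallah and Shelukhin \cite{AS}. Our first theorem covers both extremes and the Morse--Bott flows between them.

\subsection{Main results and a discussion}
Let $\varphi^t$ be the Reeb flow and set $F_T=\operatorname{Fix}(\varphi^T)$. The flow is \emph{Morse--Bott} if, for every $T>0$, the set $F_T$ is a finite disjoint union of closed submanifolds and $T_xF_T=\ker(d\varphi^T_x-\mathrm{id})$ at each of its points. Non-degenerate flows, Besse flows and the flows on all ellipsoids are examples.

\begin{TheoremX}\label{thm:A}
Assume that the Reeb flow on $M$ is Morse--Bott and dynamically convex, and that the periods of its prime closed orbits are bounded. Then:
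\begin{itemize}
\item[(i)] every non-empty set $F_T$, $T>0$, is an integral homology sphere, and in particular is connected;
\item[(ii)] the union of all closed orbits is a disjoint union of integral homology spheres $\Sigma_1,\dots,\Sigma_r$, and two closed orbits lie in the same sphere if and only if their periods are commensurable;
\item[(iii)] $\dim\Sigma_i=2n_i-1$ with $n_1+\dots+n_r=n$, and no $\Sigma_i$ is an alternating orbit.
\end{itemize}
\end{TheoremX}

Ellipsoids realize every partition of $n$, so the restriction on the dimensions is sharp. The theorem also forces long orbits. A dynamically convex Morse--Bott flow has prime closed orbits of arbitrarily large period as soon as it has a Morse--Bott family that is not a homology sphere, or two families with the same period, or $n+1$ pairwise incommensurable periods.

For a non-degenerate flow each $\Sigma_i$ is a circle. Hence the bound $n-3$ of \cite{CGG3} can be replaced by zero.

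\begin{CorollaryX}\label{cor:B}
A non-degenerate dynamically convex Reeb flow on $M$ with finitely many prime closed orbits has exactly $n$ of them, and none is alternating.
\end{CorollaryX}

Our second theorem weakens the finiteness assumption in a different way, by imposing no condition on the elliptic orbits. Let $\mathcal P_-$ be the set of prime closed orbits whose linearized return map has an odd number of eigenvalues in $(1,\infty)$, counted with multiplicity. None of these orbits is elliptic. Write $\CA(x)$ for the period of $x$.

\begin{TheoremX}\label{thm:C}
Assume that the Reeb flow on $M$ is non-degenerate and dynamically convex. Then either it has exactly $n$ prime closed orbits, or
\[
\sum_{x\in\mathcal P_-}\frac1{\CA(x)}=\infty .
\]
In particular, a flow with only finitely many non-elliptic prime closed orbits has exactly $n$ prime closed orbits.
\end{TheoremX}

The next statement needs neither convexity nor finiteness.

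\begin{CorollaryX}\label{cor:D}
If the Reeb flow on $M$ is non-degenerate and $\mathcal P_-=\emptyset$, then it has exactly $n$ prime closed orbits.
\end{CorollaryX}

For $n=2$, the set $\mathcal P_-$ consists of the positive hyperbolic orbits. Their existence on closed three-manifolds was studied in \cite{CGHP} and settled by Shibata \cite{Shi}. Corollary \ref{cor:D} also sharpens G\"urel's bound \cite{Gu} for perfect flows, by ruling out alternating orbits.

The proof of Theorem \ref{thm:A} has two parts. In Section \ref{sec:spheres} we adapt the argument of \cite{CGG1} to show that the filtered symplectic homology has rank one. This gives the theorem except for possible alternating circles, which contribute nothing to the sum in (iii).

To exclude these circles we use the product. A time at which all closed orbits nearly close up gives a class in symplectic homology, and we deform the differential by two such classes. The result behaves like the equivariant cohomology of an action of a two-torus, although no action is present. The non-alternating spheres contribute the factors of an Euler class. The product forces the weight of an alternating orbit to divide this class, and incommensurability of the periods shows that it cannot. The model for this argument is the Borel localization theorem. Maurer--Cartan deformations of symplectic cohomology appear in, e.g., \cite{Fa,PS}, and the conjugation by $e^{w/u}$ used below is familiar from \cite{BK}.

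\begin{Remark}
We do not prove the full conjecture. Dynamical convexity remains an assumption in Theorems \ref{thm:A} and \ref{thm:C}, and degenerate flows that are not Morse--Bott are not treated. Nor do we claim that the periods inside one sphere $\Sigma_i$ are those of an ellipsoid.
\end{Remark}

\section{Preliminaries}

\subsection{Conventions, notation and basics}
We denote by $\alpha$ the contact form, by $\CS$ the set of periods of all closed orbits, prime or not, and by $T_{\min}$ its least element. For a Morse--Bott flow $\CS$ is discrete.

Let $\hmu$ be the mean index and let $\mu_\pm$ be the upper and lower semicontinuous extensions of the Conley--Zehnder index $\mu$. Then
\begin{equation}\label{eq:bounds}
\hmu-(n-1)\leq\mu_-\leq\mu_+\leq\hmu+(n-1).
\end{equation}
The flow is \emph{dynamically convex} if $\mu_-\geq n+1$ for all closed orbits; in that case all mean indices are positive. On a Morse--Bott component $F$ of $F_T$ the indices $\mu_\pm$ are constant and $\mu_+-\mu_-=\dim F-1$.

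A prime orbit all of whose iterates are non-degenerate is \emph{alternating} if the parity of the index changes under iteration. A non-degenerate orbit is \emph{bad} if its index and that of the underlying prime orbit have opposite parity, and \emph{good} otherwise. A non-degenerate prime orbit lies in $\mathcal P_-$ exactly when $\mu\equiv n\pmod2$.

We use index recurrence in the following form; see \cite{Lo} and \cite[Sec.\ 5]{GG}. Fix a closed orbit $z$ and an integer $l_0$. Let $k$ be even and such that $\zeta^k$ is sufficiently close to $1$ for every unit eigenvalue $\zeta$ of the return map of $z$. Then there is an even integer $d$ with
\begin{equation}\label{eq:rec}
|d-k\hmu(z)|<\tfrac14,\qquad \mu_-(z^{k+l})=d+\mu_-(z^l)\quad(1\leq l\leq l_0).
\end{equation}

A \emph{Bohr set} is a non-empty preimage of an open set under a homomorphism from $\R$ to a torus. It meets every sufficiently long interval.

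\subsection{Background results from Floer theory}
For $t\in(0,\infty)\setminus\CS$, let $\SH^t$ be the filtered symplectic homology of $W$, with integer coefficients unless others are indicated. For $t<T_{\min}$ it is $\Z$, generated by the unit in degree $n$. The product $\SH^s\otimes\SH^t\to\SH^{s+t}$ has degree $-n$.

Loop rotation gives the operator $\Delta$ and its higher analogues. We write $E^t$ for the equivariant homology defined by the differential $\partial+u\Delta+\cdots$ on power series in $u$. Setting $u=0$ recovers the ordinary complex. The following results are used without proof.

\smallskip\noindent\textbf{(F1) Crossing a period} (Morse--Bott theory; see \cite{BO1,BO2,KvK}). Suppose that $T$ is the only period in $(a,b)$. The map $\SH^a\to\SH^b$ lies in an exact triangle whose third term is
\[
\SH^{(a,b)}_*=\bigoplus_F H_{*-\mu_-(F)}(F;\mathfrak o_F).
\]
Here $F$ runs over the components of $F_T$, and $\mathfrak o_F$ is a local system with fiber $\Z$. The same holds equivariantly, with $\R/T\Z$ acting on $F$ by the flow. For a non-degenerate orbit $y$, the system is trivial if and only if $y$ is good. Then $y$ contributes classes $\check y$ and $\hat y$ in degrees $\mu(y)$ and $\mu(y)+1$, and $\Delta\check y=\pm m\hat y$, where $m$ is the covering multiplicity.

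\smallskip\noindent\textbf{(F2) Bounded bars} (\cite{GS}; see also \cite{CGG1}). There is a constant $C$ such that $\SH^t\to\SH^{t+C}$ is zero for all $t$ and all coefficient fields.

\smallskip\noindent\textbf{(F3) Smith theory} (Seidel \cite{Se}, Shelukhin--Zhao \cite{ShZ}). Let $p$ be a prime and set $D_p(t)=\dim\SH^t(\F_p)$. Then
\begin{equation}\label{eq:smith}
D_p(t)\leq D_p(pt).
\end{equation}
More precisely, the $\Z/p$-equivariant group at level $pt$ is the limit of a spectral sequence starting from $\SH^{pt}(\F_p)\otimes H^*(B\Z/p)$. The equivariant product lifts the map $a\mapsto a^p$ to this group. After localization, it identifies the group with the tensor product of $\SH^t(\F_p)$ and the Tate cohomology of $\Z/p$.

For odd $p$ we need two consequences.
\begin{itemize}
\item[(a)] If $D_p(t)=D_p(pt)$, then $\Delta=0$ on $\SH^{pt}(\F_p)$. Indeed, the spectral sequence must collapse, and its second differential is $u\Delta$ because $\Z/p$ acts through the circle.
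\item[(b)] If $a\neq0$ and $\SH^{pt}(\F_p)$ is concentrated in the degree of $a^p$, then $a^p\neq0$. Indeed, the lift is non-zero, and in that degree the forgetful map is injective.
\end{itemize}

\smallskip\noindent\textbf{(F4) The chain-level structure.} Abouzaid, Groman and Varolgunes \cite{AGV} construct an action of the chains of the framed $E_2$ operad on the symplectic cochains of a compact set, over the Novikov ring. It induces the usual product and circle action. For $W\subset\R^{2n}$ the Novikov weights are differences of actions, so the operations respect the action filtration additively.

Over $\Q$ the operad is formal \cite{GiS,Sev}, and the bar construction replaces this algebra by a strict one, compatibly with the filtration. We obtain complexes $(A^t,d)$ over $\Q$, maps $A^s\to A^t$ for $s<t$, graded commutative products $A^s\otimes A^t\to A^{s+t}$, and operators $\Delta$ on $A^t$, which satisfy the axioms of a differential graded BV algebra. Moreover,
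\[
H(A^t,d)=\SH^t(\Q),\qquad H\big(A^t[[u]],\,d+u\Delta\big)=E^t\otimes\Q ,
\]
compatibly with the continuation maps and the product. We denote the BV bracket by $\{\cdot,\cdot\}$.

\smallskip\noindent\textbf{(F5) Positive equivariant homology} (see \cite{GH,GG}). For a non-degenerate flow, the positive equivariant homology $\CH^t$ over $\Q$ is computed by a filtered complex with one generator of degree $\mu(y)$ for each good orbit $y$. The total homology is $\Q$ in degrees $n+1,n+3,\dots$ and zero otherwise. If $B\subset W$ is a ball centered at the origin and $K$ is large, then $\CH^t\to\CH^{Kt}$ factors through $\CH^{Kt}(B)$, whose dimension is $O(t)$.

\section{Homology spheres of closed orbits}\label{sec:spheres}

In Sections \ref{sec:spheres}--\ref{sec:proofA} the flow satisfies the hypotheses of Theorem \ref{thm:A}. Since $\CS$ is discrete, there are finitely many prime periods.

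\subsection{Rank one}
The next proof follows that of \cite[Thm.\ C]{CGG1}.

\begin{Proposition}\label{prop:rank}
For every $t$, the group $\SH^t$ is isomorphic to $\Z$ and lies in a single degree $n+2N(t)$, where $N(t)\in\Z$.
\end{Proposition}

\begin{proof}
For each prime period $T$ and each component of $F_T$, choose a closed orbit of period $T$ in that component. This gives a finite collection of orbits $z_i$, and every component of every fixed point set contains an iterate of one of them. Set $s_i=\hmu(z_i)/\CA(z_i)>0$.

Fix $l_0>1+C/T_{\min}$ and a small $\eps>0$. There is a Bohr set of times $\tau$ for which each $z_i$ has an iteration number $k_i$ satisfying \eqref{eq:rec}, with an even integer $d_i$, and $0<\tau-k_i\CA(z_i)<\eps$. Then $|d_i-s_i\tau|<1/2$.

Let such a time $\tau$ be large, and consider a bar of degree $q$ over $\F_p$ that contains $\tau$. By (F1) and (F2), it begins at the period of an orbit $z_i^k$ with $k\leq k_i$, and $\mu_-(z_i^k)\leq q\leq\mu_+(z_i^k)+1$. It ends at the period of an orbit $z'=z_{i'}^{k_{i'}+l}$ with $1\leq l\leq l_0$, and $\mu_-(z')\leq q+1\leq\mu_+(z')+1$.

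Both periods are within $C$ of $\tau$. By \eqref{eq:bounds}, $q=s_i\tau+O(1)=s_{i'}\tau+O(1)$. For large $\tau$ this forces $s_i=s_{i'}$, and so $d_i=d_{i'}$. Now \eqref{eq:bounds} gives $q\leq d_i+n$, while \eqref{eq:rec} and dynamical convexity give $q+1\geq d_i+n+1$. Thus $q\equiv n\pmod2$.

Each component of $F_T$ carries a nowhere vanishing vector field. By (F1), the Euler characteristic of $\SH^t$ is therefore $(-1)^n$ for all $t$. Hence $D_p(t)\geq1$ for all $t$, and $D_p(\tau)=1$.

Let $I\subset(0,\infty)$ be an open interval free of periods. For large $k$, the interval $p^kI$ contains a time $\tau$ as above, so $D_p=1$ on $I$ by \eqref{eq:smith}. This holds for every prime and $\SH^t$ is finitely generated, so $\SH^t\cong\Z$. The parity of its degree is given by the Euler characteristic.
\end{proof}

Choose generators $e_t\in\SH^t$, locally constant in $t$. For degree reasons $e_t$ has a unique homogeneous lift to $E^t$, denoted by the same symbol, and $E^t=\Z[u]e_t$.

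\subsection{The spheres and their Euler numbers}

\begin{Proposition}\label{prop:wall}
Let $T$ be the only period in $(a,b)$. Then $F_T$ is an odd-dimensional integral homology sphere. The map $E^a\to E^b$ is
\[
e_a\mapsto\chi(T)\,u^{j(T)}e_b,\qquad j(T)=N(b)-N(a)\geq0,\quad 0\neq\chi(T)\in\Z .
\]
If $F_T$ is a bad orbit, then $j(T)=0$ and $\chi(T)=\pm2$. Otherwise $\dim F_T=2j(T)-1$, and $|\chi(T)|/T^{j(T)}$ depends only on the set $F_T$.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:rank}, $\dim\SH^{(a,b)}\leq2$ over every field. Over $\F_2$ each component of $F_T$ contributes at least two. So $F_T$ is connected and has the mod $2$ homology of a sphere. Its Euler characteristic vanishes, so its dimension is an odd number $2j-1$.

If $j>1$, then $H^1(F_T;\F_2)=0$. Hence $F_T$ is orientable and $\mathfrak o$ is trivial, and the bound over all fields $\F_p$ shows that $F_T$ is an integral homology sphere. If $j=1$, it is a circle.

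For a bad orbit, $\SH^{(a,b)}=\Z/2$, and so $\SH^a\to\SH^b$ is multiplication by $\pm2$.

In all other cases, (F1) and Poincar\'e duality identify the equivariant group of the interval $(a,b)$ with $H^*_{S^1}(F_T;\Z)$. This ring is $\Z[u]/(\kappa u^j)$, where $\kappa u^j$ is the transgression of the top class. The action is locally free, so $\kappa\neq0$. The exact triangle now gives $j(T)=j$ and $\chi(T)=\pm\kappa$. Passing to a $k$-fold cover of the acting circle multiplies $\kappa$ by $k^j$, which proves the last assertion.
\end{proof}

Divide $\CS$ into commensurability classes, numbered $1,\dots,r$. Let $T_i$ be twice the least common multiple of the prime periods in class $i$. Then $\Sigma_i:=F_{T_i}$ is the union of the closed orbits in that class. Parts (i) and (ii) of Theorem \ref{thm:A} follow.

For $T$ in class $i$ and $k\geq0$ we have $F_{T+kT_i}=F_T$. If this set is a circle, its covering multiplicities at the two times have the same parity. Therefore
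\begin{equation}\label{eq:shift}
j(T+kT_i)=j(T),\qquad \chi(T+kT_i)=\pm\chi(T)\,(1+kT_i/T)^{j(T)} .
\end{equation}
In the same way, $j(T_i-T)=j(T)$ if $T<T_i$.

Write $\dim\Sigma_i=2n_i-1$ and $j_i=j(T_i)$. Then $j_i=n_i$, unless $\Sigma_i$ is an alternating orbit, in which case $j_i=0$.

\begin{Proposition}\label{prop:sum}
We have $j_1+\dots+j_r=n$.
\end{Proposition}

\begin{proof}
Write $N=\sum N_i$, where $N_i(t)$ is the sum of $j(T)$ over the periods $T<t$ in class $i$. By \eqref{eq:shift}, there is a number $\rho_i$ such that $N_i(t)-\rho_it$ is $T_i$-periodic. The symmetry of $j$ gives
\[
N_i(t)+N_i(T_i-t)=\rho_iT_i-j_i\qquad\text{for almost all } t\in(0,T_i).
\]
So this periodic function has mean value $-j_i/2$.

The real cohomology of the orbifold $\Sigma_1/S^1$ is $\R[u]/(u^{n_1})$, and $d\alpha$ represents a non-zero multiple of $u$. Hence $\alpha|_{\Sigma_1}$ is a contact form near some point. Let $z$ be the orbit of period $T_1$ through that point. Its return map splits symplectically as $\mathrm{id}\oplus\Psi$. No eigenvalue of $\Psi$ is a root of unity, because $F_{kT_1}=\Sigma_1$ for all $k$. By the iteration formula,
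\[
\tfrac12\big(\mu_-(z^k)+\mu_+(z^k)\big)-k\hmu(z)=\sum_\nu\big(1-2\{k\theta_\nu\}\big),
\]
where the $\theta_\nu$ are irrational and the braces denote fractional parts. The average of the right-hand side over $k$ is zero.

On the other hand, (F1) and Proposition \ref{prop:wall} give
\[
\tfrac12\big(\mu_-(z^k)+\mu_+(z^k)\big)=n+N(kT_1-0)+N(kT_1+0),
\]
whether or not $z^k$ is bad. The expression $N_i(kT_1-0)+N_i(kT_1+0)-2\rho_ikT_1$ equals $-j_1$ for $i=1$. For $i\neq1$ its average over $k$ is $-j_i$, since $kT_1$ is equidistributed modulo $T_i$. Comparing the two formulas, we see that the terms linear in $k$ cancel and that $n=\sum j_i$.
\end{proof}

To complete the proof of Theorem \ref{thm:A}, it remains to show that no $\Sigma_i$ is an alternating orbit.

\section{Deformation by recurrent classes}

\subsection{Recurrent times}
Call $\tau$ \emph{$\eps$-recurrent} if there are positive integers $k_i(\tau)$ with
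\[
0<\tau-k_i(\tau)T_i<\eps\qquad(i=1,\dots,r).
\]
Such times exist for every $\eps>0$.

Fix $J\geq n$, a number $\eps<T_{\min}/J$, and two $\eps$-recurrent times $\tau_1$ and $\tau_2$. Below, $m=(m_1,m_2)$ is a pair of non-negative integers with $|m|=m_1+m_2\leq J$. We write $m\tau=m_1\tau_1+m_2\tau_2$ and $k_i=(k_i(\tau_1),k_i(\tau_2))$.

Call $t>0$ \emph{regular} if $[t,t+J\eps]$ contains no period. For every $i$, the difference $m\tau-(m\cdot k_i)T_i$ lies in $[0,J\eps)$. By \eqref{eq:shift}, for regular $t$ we therefore have
\begin{equation}\label{eq:add}
N(t+m\tau)=N(t)+m_1N(\tau_1)+m_2N(\tau_2).
\end{equation}
The same holds for $t=0$ and $m\neq0$, with $N(0)=0$. Thus we can define integers $c_t(m)$ by
\[
e_{\tau_1}^{m_1}e_{\tau_2}^{m_2}\,e_t=c_t(m)\,e_{t+m\tau}.
\]
The same definition applies with $t+k\tau$ in place of $t$, and associativity gives
\begin{equation}\label{eq:cocycle}
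c_t(m)=c_t(k)\,c_{t+k\tau}(m-k)\qquad\text{for } k\leq m .
\end{equation}

Suppose that regular numbers $a<b$ are separated by a single period $T$, of class $i$. Then $a+m\tau$ and $b+m\tau$ are separated by the single period $T+(m\cdot k_i)T_i$. We denote the number $\chi$ of that period by $\chi_T(m)$.

\subsection{Two consequences of the BV structure}
Set $(m)_k=m!/(m-k)!$ in multi-index notation. This is a polynomial in $m$ with top-degree term $m^k$, and it vanishes at non-negative integer points unless $k\leq m$.

\begin{Proposition}\label{prop:poly}
Let $a<b$ be regular and separated by a single period $T$, and put $j=j(T)$. There are rational numbers $\beta_k$, $|k|\leq j$, such that for all $|m|\leq J$
\begin{equation}\label{eq:poly}
\chi_T(m)\,c_a(m)=\sum_{|k|\leq j,\ k\leq m}\beta_k\,(m)_k\,c_{b+k\tau}(m-k).
\end{equation}
\end{Proposition}

Suppose that $c_b(m)\neq0$ for all $|m|\leq J$. Then \eqref{eq:cocycle} and \eqref{eq:poly} show that $\chi_Tc_a/c_b$ agrees with the polynomial
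\[
f_T(m)=\sum_{|k|\leq j}\frac{\beta_k}{c_b(k)}\,(m)_k .
\]
Let $h_T\in\Q[v_1,v_2]$ be the homogeneous part of $f_T$ of degree $j$.

\begin{Proposition}\label{prop:div}
Let $s=s_0<\dots<s_l=s'$ and $t$ be regular, as well as $s+t$ and $s'+t$, and suppose that $c_x(m)\neq0$ for all these numbers $x$ and all $|m|\leq J$. Assume that:
\begin{itemize}
\item $s_{\nu-1}$ and $s_\nu$ are separated by a single period $S_\nu$;
\item $s+t$ and $s'+t$ are separated by a single period $S$;
\item $N(s')-N(s)\leq J$ and $e_{s'}e_t\neq0$.
\end{itemize}
Then $h_S$ divides $h_{S_1}\cdots h_{S_l}$ in $\Q[v_1,v_2]$.
\end{Proposition}

\begin{proof}[Proof of Propositions \ref{prop:poly} and \ref{prop:div}]
We work with the algebra of (F4) and use the cohomological degree, that is, $n$ minus the homological one. Thus $e_t$ has degree $-2N(t)$, the variable $u$ has degree $2$, and $d_u=d+u\Delta$ has degree $1$. All the $d$- and $d_u$-cohomology groups are even.

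\smallskip\noindent\emph{Step 1: A Maurer--Cartan element.}
Introduce variables $\lambda_i$ of degree $2N(\tau_i)+2$, $i=1,2$, and set $\lambda^m=0$ for $|m|>J$. There is an element of degree $2$,
\[
w=\sum_{m\neq0}\lambda^mw_m,\qquad w_m\in A^{m\tau}[[u]],
\]
whose linear coefficients represent $e_{\tau_1}$ and $e_{\tau_2}$, and which satisfies
\begin{equation}\label{eq:MC}
d_uw+\tfrac12\{w,w\}=0 .
\end{equation}
To see this, solve for $w_m$ by induction on $|m|$. The lower-order terms give a $d_u$-cocycle of odd degree in $A^{m\tau}[[u]]$, and such a cocycle is exact.

\smallskip\noindent\emph{Step 2: The deformed complex.}
For regular $t$ set
\[
\mathbf A^t=\bigoplus_{|m|\leq J}\lambda^mA^{t+m\tau}[[u]],\qquad \delta=d_u+\{w,\cdot\}.
\]
By \eqref{eq:MC}, $\delta^2=0$. The $\lambda$-adic spectral sequence collapses for parity reasons. Hence $H(\mathbf A^t,\delta)$ is a free $\Q[u]$-module with a homogeneous basis $\bb^t_k$, $|k|\leq J$.

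We can represent $\bb_k^t$ by a cocycle that involves only the powers $\lambda^{k'}$ with $k'\geq k$, and whose $\lambda^k$-coefficient represents $e_{t+k\tau}$. By \eqref{eq:add},
\[
\deg\bb^t_k=2|k|-2N(t).
\]
Comparing degrees, we find that the continuation map from $a$ to $b$ has the form
\begin{equation}\label{eq:cont}
\bb^a_0\mapsto\sum_{|k|\leq j}\beta_k\,u^{j-|k|}\,\bb^b_k,\qquad\beta_k\in\Q .
\end{equation}

\smallskip\noindent\emph{Step 3: Conjugation.}
The BV identity and \eqref{eq:MC} give $d_u(e^{w/u}x)=e^{w/u}\delta x$. Thus multiplication by the finite sum $e^{w/u}$ defines a map
\[
H(\mathbf A^t,\delta)\to\bigoplus_m\lambda^mE^{t+m\tau}\otimes\Q[u^{-1}],
\]
which commutes with continuation maps.

The $\lambda^m$-coefficient of $e^{w/u}\bb^t_k$ is zero unless $m\geq k$, and its pole in $u$ has order at most $|m-k|$. Multiplying it by $u^{|m-k|}$ gives a $d_u$-cocycle with the degree of $e_{t+m\tau}$. Only the linear terms of $w$ contribute to the reduction of this cocycle modulo $u$. The reduction is therefore the product of $e_{t+k\tau}$ with the corresponding monomial in $e_{\tau_1}$ and $e_{\tau_2}$, divided by $(m-k)!$. So the class of the coefficient is
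\[
\frac{c_{t+k\tau}(m-k)}{(m-k)!}\;u^{-|m-k|}\,e_{t+m\tau}.
\]
Apply $e^{w/u}$ to \eqref{eq:cont} and compare the coefficients of $\lambda^m$. Continuation sends $e_{a+m\tau}$ to $\chi_T(m)u^je_{b+m\tau}$, and we obtain \eqref{eq:poly}.

\smallskip\noindent\emph{Step 4: The product.}
Now set $u=0$. The groups $\mathbf H^t=H(\mathbf A^t/u,\delta)$ have the $\Q$-basis $\bb_k^t$. Modulo $u$, the operator $\delta$ is a derivation of the product. So there are products $\mathbf H^s\otimes\mathbf H^t\to\mathbf H^{s+t}$, compatible with continuation.

Differentiating \eqref{eq:MC} shows that $v_i=\lambda_i\,\partial w/\partial\lambda_i$ is a $\delta$-cocycle. Multiplication by $v_1$ and $v_2$ makes each $\mathbf H^t$ a $\Q[v_1,v_2]$-module. The continuation maps are linear and the products are bilinear over this ring. Comparing degrees and leading terms in $\lambda$ gives
\[
v^k\,\bb_0^t=c_t(k)\,\bb^t_k\qquad\text{in }\mathbf H^t .
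\]
When the numbers $c_t(k)$ are non-zero, the classes $v^k\bb_0^t$, $|k|\leq J$, thus form a basis. In these terms \eqref{eq:cont} becomes $\bb_0^a\mapsto h_T(v)\,\bb_0^b$.

In the setting of Proposition \ref{prop:div}, the assumption $e_{s'}e_t\neq0$ gives $\bb_0^{s'}\bb_0^t=c\,\bb_0^{s'+t}$ with $0\neq c\in\Q$. We also have $\bb_0^s\bb_0^t=g(v)\,\bb_0^{s+t}$ for some homogeneous polynomial $g$. Continue the last identity from $s$ to $s'$. The result is
\[
c\,h_{S_1}\cdots h_{S_l}\,\bb_0^{s'+t}=g\,h_S\,\bb_0^{s'+t}.
\]
The polynomials here have degree $N(s')-N(s)\leq J$, so they are equal.
\end{proof}

\subsection{The structure constants are units}
In the next lemma there is a single recurrent time $\tau$, and $m$ is an integer.

\begin{Lemma}\label{lem:units}
Let $p>n$ be a prime, let $X\subset(0,\infty)\setminus\CS$ be finite, and fix $J$. If $\eps$ is small enough, then for every $\eps$-recurrent $\tau$ the integers $c_t(m)$, with $t\in X$ and $0\leq m\leq J$, are prime to $p$.
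\end{Lemma}

\begin{proof}
The numbers $c_t(m)$ depend only on the component of $(0,\infty)\setminus\CS$ containing $t$, once $\eps$ is small. We may therefore assume that $X$ has exactly one point in each of the first few components.

Choose a power $q\geq\max\{J,2n\}$ of $p$ with the following property: for every period $T<\max X$, of class $i$, the number $q$ does not divide $\chi(T)$ and $qT_i/T$ is $p$-adically divisible by $p$. By \eqref{eq:shift}, the integers $\chi_T(q)$ and $\chi_T(0)$ then have the same $p$-adic valuation, whatever $\tau$ is. Take $\eps$ so small that the preceding discussion applies with $q$ in place of $J$ and the points of $X$ are regular. By \eqref{eq:cocycle}, it suffices to prove that $p\nmid c_t(q)$ for $t\in X$.

For the first point of $X$, the class $e_t$ is the unit up to sign. By \eqref{eq:add} and (F3)(b), applied repeatedly, $e_\tau^q\neq0$ modulo $p$. This proves the claim for the first point.

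Suppose that the claim holds for $a\in X$. Let $b$ be the next point of $X$, let $T$ be the period between them, and set $j=j(T)\leq n$ and $\gamma_i=c_{b+i\tau}(1)$. For $m\geq j$, identity \eqref{eq:poly} reads
\[
\chi_T(m)\,c_a(m)=f(m)\,\gamma_j\cdots\gamma_{m-1},\qquad f(m)=\sum_{k\leq j}\beta_k\,(m)_k\,\gamma_k\cdots\gamma_{j-1}.
\]
Setting $m=0$ in \eqref{eq:poly} gives $\beta_0=\chi_T(0)$.

The polynomial $\tilde f=\gamma_j\cdots\gamma_{q-1}f$ has degree at most $j$ and takes integer values at $m=j,\dots,2j$. Since $p>j$, its coefficients are $p$-integral. Hence $\tilde f(q)\equiv\tilde f(0)\pmod q$, that is,
\[
\chi_T(q)\,c_a(q)\equiv\chi_T(0)\,c_b(q)\pmod q .
\]
The left-hand side has the valuation of $\chi_T(0)$, which is less than that of $q$. Therefore $p\nmid c_b(q)$.
\end{proof}

We return to two recurrent times and compute $h_T$ modulo $p$.

\begin{Lemma}\label{lem:top}
In the setting of Proposition \ref{prop:poly}, let $T$ be of class $i$, let $p>n$ be a prime, and let $J=2p^2$. Suppose that $\chi(T)$, $T_i/T$ and all the numbers $c_a(m)$ and $c_b(m)$ are $p$-adic units, and that $k_i\not\equiv(0,0)\pmod p$. Then $h_T$ has $p$-integral coefficients and
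\[
h_T(v)\equiv\sigma\,(k_i\cdot v)^{j}\pmod p
\]
for some unit $\sigma$.
\end{Lemma}

\begin{proof}
Set $Z=1+(m\cdot k_i)T_i/T$. By \eqref{eq:shift}, $f_T(m)$ is a $p$-adic unit times $Z^j$ for $|m|\leq J$. Interpolation on $\{0,\dots,j\}^2$ shows that $f_T$ has $p$-integral coefficients.

We may assume that $k_i(\tau_1)$ is a unit. Then $f_T=\sum_{\nu\leq j}a_\nu(m_2)Z^\nu$, where $a_\nu$ is a $p$-integral polynomial of degree at most $j-\nu$.

Fix $m_2\in\{0,\dots,j\}$. As $m_1$ runs from $0$ to $p^2-1$, the number $Z$ takes every residue modulo $p^2$. So we can choose $j+1$ values of $m_1$ for which $Z=pY$, with the numbers $Y$ distinct modulo $p$. At these points $p^j$ divides $f_T$. Interpolation in $Y$ shows that $p^j$ divides $p^\nu a_\nu(m_2)$.

Thus, for $\nu<j$, the polynomial $a_\nu$ vanishes modulo $p$ at $j+1$ points, and hence identically modulo $p$. We conclude that $f_T\equiv a_jZ^j$. The constant $a_j$ is a unit because $f_T(0)$ is.
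\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

Arguing by contradiction, assume that $\Sigma_r$ is an alternating orbit $y$. Then $T_r=2\CA(y)$ and $j_r=0$.

\smallskip\noindent\emph{Step 1: Two action intervals.}
Choose $\eta<T_{\min}/3$ so that $\CA(y)$ is the only period within $3\eta$ of $\CA(y)$, and put $t_*=\CA(y)+\eta$. By Lemma \ref{lem:units}, applied with any prime greater than $n$, there are $\eps_0<\eta$ and an $\eps_0$-recurrent time $\tau_0$ with $e_{\tau_0}e_{t_*}\neq0$.

Set $s=\tau_0-\eps_0$ and $s'=\tau_0$. The periods between $s$ and $s'$ are the numbers $S_i=k_i(\tau_0)T_i$, $i=1,\dots,r$. They are distinct, since they are incommensurable. By Proposition \ref{prop:sum}, $N(s')-N(s)=n$.

Set $S=S_r+\CA(y)$, and choose $t\in(\CA(y),t_*)$ so close to $\CA(y)$ that $s+t<S$. Then $S$ is the only period in $[s+t,s'+t]$. It is the period of an odd iterate of $y$, so $j(S)=1$. The product $e_{s'}e_t$ is non-zero, since its continuation $e_{\tau_0}e_{t_*}$ is non-zero.

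Let $X$ consist of $s$, $s'$, $t$, $s+t$, $s'+t$ and one point between each two consecutive numbers $S_i$.

\smallskip\noindent\emph{Step 2: A prime and two recurrent times.}
Let $\mathbb T$ be the closure of the line $\R\,(1/T_1,\dots,1/T_r)$ in $\R^r/\Z^r$. It is a subtorus; let $\Gamma\subset\Z^r$ be its lattice. The $T_i$ are pairwise incommensurable, so the coordinate functions on $\Gamma$ are non-zero and pairwise non-proportional. Hence there are $\gamma,\gamma'\in\Gamma$ with
\[
\gamma_r=0,\qquad\gamma_i\neq0\ \ (i<r),\qquad\gamma'_r\neq0 .
\]

Choose a prime $p>n$ such that these non-zero coordinates are $p$-adic units, and so are the numbers $\chi(S_i)$, $T_i/S_i$, $\chi(S)$ and $T_r/S$. Put $J=2p^2$.

For every $\eps>0$ there is an $\eps$-recurrent time $\tau$ with $k_i(\tau)\equiv\gamma_i\pmod p$ for all $i$. Indeed, take a large $x$ whose image in $\mathbb T$ is very close to $\gamma/p$, and set $\tau=px+\eps/2$. The same is true for $\gamma'$.

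Choose $\tau_1$ in this way for $\gamma$, with $\eps$ so small that $J\eps<T_{\min}$, the points of $X$ are regular, and Lemma \ref{lem:units} applies to $X$. Then choose $\tau_2$ for $\gamma'$, with a still smaller $\eps$, so that the lemma applies to the finite set $\{x+m_1\tau_1: x\in X,\ 0\leq m_1\leq J\}$. By \eqref{eq:cocycle}, all the integers $c_x(m_1,m_2)$ with $x\in X$ and $|m|\leq J$ are prime to $p$.

\smallskip\noindent\emph{Step 3: The contradiction.}
By Proposition \ref{prop:div}, the linear form $h_S$ divides $h_{S_1}\cdots h_{S_r}$ over $\Q$. By Lemma \ref{lem:top}, all these polynomials are $p$-integral, and up to units
\[
h_S\equiv v_2,\qquad h_{S_i}\equiv(\gamma_iv_1+\gamma'_iv_2)^{j_i}\pmod p .
\]
By Gauss's lemma, the divisibility persists modulo $p$. So $v_2$ divides the product of the forms $(\gamma_iv_1+\gamma_i'v_2)^{j_i}$ in $\F_p[v_1,v_2]$. This is impossible, because $j_r=0$ and $\gamma_i\not\equiv0$ for $i<r$.

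Thus no $\Sigma_i$ is an alternating orbit. Hence $j_i=n_i$ for all $i$, and Proposition \ref{prop:sum} completes the proof of Theorem \ref{thm:A} and of Corollary \ref{cor:B}. \qed

\section{Proofs of Theorem \ref{thm:C} and Corollary \ref{cor:D}}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume that the series over $\mathcal P_-$ converges. By Corollary \ref{cor:B}, it is enough to show that there are finitely many prime closed orbits.

\smallskip\noindent\emph{Step 1: The series over all prime orbits converges.}
Let $G_+(t)$ and $G_-(t)$ be the numbers of good orbits of period less than $t$ with index congruent to $n+1$ and to $n$ modulo $2$, respectively. The orbits counted by $G_-$ are iterates of elements of $\mathcal P_-$, so $G_-(t)=O(t)$.

In the complex of (F5), the cycles of parity $n+1$ at level $t$ span a space of dimension at least $G_+(t)-G_-(t)$. Those that are boundaries at level $Kt$ form a subspace of dimension at most $G_-(Kt)$. Hence
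\[
G_+(t)\leq2G_-(Kt)+O(t)=O(t).
\]
Every odd iterate of a prime orbit is good. It follows that the sum $\Lambda$ of $1/\CA(x)$ over all prime orbits is finite. The number of all closed orbits of period less than $t$ is then $\Lambda t+o(t)$.

\smallskip\noindent\emph{Step 2: A uniform bound on the rank.}
By (F1) and (F2), for $t>C$ the number $D_p(t)$ is at most twice the number of closed orbits with period in $[t-C,t]$. Let $I$ be an open interval free of periods. By \eqref{eq:smith}, $D_p\geq D_p|_I$ on $p^kI$. Averaging over $p^kI$ and letting $k\to\infty$ gives
\[
D_p\leq D:=2C\Lambda\qquad\text{for every prime } p .
\]
Over $\F_2$ every closed orbit contributes two dimensions in (F1). So at most $D$ closed orbits have the same period, and each commensurability class contains at most $D$ prime orbits.

\smallskip\noindent\emph{Step 3: Intervals on which the bars form chains.}
Let $p$ be odd, and let $I$ be an interval free of periods on which $D_p$ attains its maximum. By \eqref{eq:smith} and (F3)(a), $\Delta=0$ on $\SH^t(\F_p)$ for $t\in p^kI$, $k\geq1$.

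Let $T\in p^kI$ be a period with $T/p\notin\CS$. The orbits of period $T$ then have multiplicities prime to $p$. For a short interval $(a,b)$ around $T$, the space $V=\SH^{(a,b)}(\F_p)$ is spanned by the classes $\check y$ and $\hat y$ of the good orbits of period $T$. The kernel and the image of $\Delta$ on $V$ both equal the span $\hat V$ of the classes $\hat y$.

The exact triangle commutes with $\Delta$ up to sign, and $\Delta$ vanishes on its other two terms. So the image of $\SH^b$ in $V$ lies in $\ker\Delta$, and the connecting map kills $\operatorname{im}\Delta$. This image is therefore exactly $\hat V$. In other words, each good orbit $y$ of period $T$ ends one bar of degree $\mu(y)-1$ and begins one bar of degree $\mu(y)+1$, and no other bars end or begin at $T$.

Cut $p^kI$ into intervals $L$ of length $p/(8\Lambda)$. By Step 1, for large $k$ fewer than a third of them have $(L/p)\cap\CS\neq\emptyset$, and fewer than a third contain the periods of more than $p$ closed orbits. Hence there are intervals $L$ with neither property, arbitrarily far from the origin. On such an interval the bars join into at most $D$ chains. Every good orbit with period in $L$ lies on one chain, and the index increases by two from each orbit of a chain to the next.

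\smallskip\noindent\emph{Step 4: A cluster of good orbits.}
Suppose that there are infinitely many prime orbits. By Step 2, there are infinitely many commensurability classes.

We claim that a Bohr set $U$ contains an odd multiple of $T$ for all $T>0$ outside finitely many commensurability classes. To see this, choose a real trigonometric polynomial $f$ with positive mean value such that $f\leq0$ outside $U$. Suppose that $2T\omega\notin\Z$ for all the non-zero frequencies $\omega$ of $f$. Then the average of $f((2k+1)T)$ over $k\geq0$ is the mean value of $f$. The claim follows.

Applying the claim repeatedly, we find distinct prime orbits $x_1,\dots,x_l$, with $l>nD$, and a Bohr set $U$ with the following property. For every $t\in U$, each $x_i$ has an odd iterate $y_i$ with
\[
|\CA(y_i)-t|<\min\{1,1/s_i\},\qquad s_i=\hmu(x_i)/\CA(x_i).
\]
The orbits $y_i$ are good, and $|\mu(y_i)-s_it|<n$ by \eqref{eq:bounds}.

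Choose $p$ so large that every interval of length $p/(8\Lambda)-2$ meets $U$. Take an interval $L$ as in Step 3, far from the origin, and a point $t\in U$ at distance at least one from the complement of $L$.

If $y_i$ and $y_{i'}$ lie on the same chain, their indices differ by at most $2p$. For large $t$ this forces $s_i=s_{i'}$. So the indices of the orbits $y_i$ on one chain lie in an open interval of length $2n$. They are distinct and have the same parity, so there are at most $n$ of them. Hence $l\leq nD$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
If $\mathcal P_-=\emptyset$, all good orbits have index congruent to $n+1$ modulo $2$. The differential in (F5) vanishes, so these indices are $n+1,n+3,\dots$. In particular, every prime orbit has index at least $n+1$, and then so do its iterates; see \cite[Sec.\ 4]{GG}. The flow is thus dynamically convex, and Theorem \ref{thm:C} applies.
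\end{proof}

\end{document}
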